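\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\usepackage[width=6.4in,height=8.5in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Dc}{\mathscr D}
\newcommand{\Mc}{\mathscr M}
\newcommand{\Xc}{\mathscr X}
\newcommand{\Yc}{\mathscr Y}
\newcommand{\Uc}{\mathscr U}
\newcommand{\dbar}{\overline\partial}

\begin{document}

\title[Mean dimension of spaces of entire hypersurfaces]
{Mean dimension results for entire hypersurfaces with bounded local volume}
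\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the mean dimension of Gromov's space of complex hypersurfaces of $\C^n$ whose volume in every unit ball is at most $d$. Outside an explicit discrete set of values of $d$, it equals twice the largest self-intersection density of such hypersurfaces. We deduce the sharp constant in its growth as $d\to\infty$, and the exact range of $d$ in which it is positive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This section first recalls the problem and the earlier work on it. Two groups of results follow, one on Gromov's spaces and one on arbitrary invariant families of hypersurfaces. A plan of the paper closes the section.

\subsection{Background}

Throughout, $n\geq2$, $\Gamma=\Z^{2n}\subset\C^n$, $Q_L=[0,L]^{2n}$, and $B(x,r)$ is an open Euclidean ball. We write $v_k=\pi^k/k!$ for the volume of the unit ball of $\C^k$. We use $dd^c=\frac i\pi\partial\dbar$, and we identify a real $(1,1)$-current $T=\frac i2\sum T_{jk}\,dz_j\wedge d\bar z_k$ with the Hermitian matrix $(T_{jk})$. Its {\it trace measure} is $\sigma_T=\tr T$. A smooth form $\theta$ satisfies $\theta^n/n!=\det\theta\,dV$.

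Let $\Dc$ be the set of effective divisors on $\C^n$, including the zero divisor. We regard them as currents, so that $\Div f=dd^c\log|f|$, and we call $f$ an {\it equation} of $\Div f$. For $Z\in\Dc$ the measure $\sigma_Z$ is the $(2n-2)$-dimensional volume on $Z$, counted with multiplicities. For a suitable sequence of test forms $\phi_j$, the distance
$$\dist(Z,Z')=\sum_{j\geq1}2^{-j}\min\big(1,|\langle Z,\phi_j\rangle-\langle Z',\phi_j\rangle|\big)$$
induces the weak topology on $\Dc$. Let $\tau_aZ$ be the translate of $Z$ by $-a$, and put
$$\dist_L(Z,Z')=\max_{a\in\Gamma\cap Q_L}\dist(\tau_aZ,\tau_aZ').$$

A continuous map on a compact metric space is an {\it $\varepsilon$-embedding} if its fibers have diameter less than $\varepsilon$. The least covering dimension of a compact metrizable target of such a map is denoted by $\Widim_\varepsilon$. The {\it mean dimension} of a compact $\Gamma$-invariant set $\Xc\subset\Dc$ is
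$$\mdim\Xc=\lim_{\varepsilon\to0}\ \lim_{L\to\infty}L^{-2n}\,\Widim_\varepsilon(\Xc,\dist_L).$$
The limits exist and the result does not depend on the distance \cite{G,LW}. It counts the real parameters of $\Xc$ per unit volume of $\C^n$.

Gromov \cite{G} introduced this invariant and raised the problem of evaluating it on two kinds of nonlinear holomorphic moduli spaces. The first consists of holomorphic maps with bounded derivative. The second consists of $k$-dimensional complex subvarieties whose volume in every unit ball is at most $d$. For the second kind he showed that the mean dimension is finite, and he identified $d^{k+1}$ as the relevant order of growth. His estimates involve unspecified constants, and his lower bound requires $d$ to be large.

For maps from $\C$ to $\mathbb P^N$, that is, for Brody curves, the problem has been solved. The mean dimension is $2(N+1)$ times the largest energy density. The lower bound is due to Matsuo and Tsukamoto \cite{MT} and the upper bound to Tsukamoto \cite{Ts}. We know of no corresponding formula for subvarieties of positive dimension, nor of a determination of the constant in the growth rate, even for curves in $\C^2$. Here we obtain both for the spaces of hypersurfaces
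$$\Mc_d=\big\{Z\in\Dc:\ \sigma_Z(B(x,1))\leq d\ \text{ for all }x\in\C^n\big\},\qquad d>0.$$
These spaces are translation invariant and compact (Lemma \ref{L:compact}).

\subsection{Results for Gromov's spaces}

Fix a smooth radial function $\kappa\geq0$ of integral $1$ with compact support in $B(0,1)$. Set $\kappa_r(z)=r^{-2n}\kappa(z/r)$ and $\theta_{Z,r}=Z*\kappa_r$.

\begin{definition}\label{D:rho}
The self-intersection density of a compact $\Gamma$-invariant set $\Xc\subset\Mc_d$ is
$$\rho(\Xc)=\lim_{L\to\infty}\ \sup_{Z\in\Xc}\ \frac1{L^{2n}}\int_{Q_L}\frac{\theta_{Z,1}^n}{n!}\,.$$
\end{definition}

This limit exists and does not depend on $\kappa$ (Lemma \ref{L:density}). If $\Xc$ consists of the translates of the lift of a divisor $D$ on $\C^n/\Gamma$, then $\rho(\Xc)=D^n/n!$ is the Riemann-Roch number of $D$. Our main result is the following formula.

\begin{theorem}\label{T:formula}
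Let $n\geq2$ and let $d>0$ be such that $d/v_{n-1}$ is not an integer. Then
$$\mdim\Mc_d=2\rho(\Mc_d).$$
\end{theorem}

The next two theorems are explicit, and they exclude no value of $d$. One gives the sharp growth rate.

\begin{theorem}\label{T:growth}
For each $n\geq2$ there is a constant $C$ such that, for all $d>0$,
$$2\Big(\frac{(n-1)!\,d}{\pi^n}\Big)^n\big(1-Cd^{-(2n+1)/4}\big)\leq\mdim\Mc_d\leq2\Big(\frac{(n-1)!\,d}{\pi^n}\Big)^n.$$
\end{theorem}

For curves in $\C^2$ this gives $\mdim\Mc_d\sim2d^2/\pi^4$. The other locates the point where the mean dimension becomes positive.

\begin{theorem}\label{T:threshold}
Let $n\geq2$. Then $\mdim\Mc_d>0$ if and only if $d>v_{n-1}$.
\end{theorem}

Two things are left open. When $d/v_{n-1}$ is an integer $\geq2$, our arguments give only
$$2\sup_{d'<d}\rho(\Mc_{d'})\leq\mdim\Mc_d\leq2\rho(\Mc_d)$$
in place of Theorem \ref{T:formula}. Also, we do not treat subvarieties of higher codimension.

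\subsection{Results for invariant families}

The theorems above come from two estimates that apply to any invariant family. The hypersurfaces may be singular or non-reduced, and the forms $\theta_{Z,r}$ may degenerate on arbitrarily large regions.

\begin{theorem}\label{T:upper}
Every compact $\Gamma$-invariant set $\Xc\subset\Mc_d$ satisfies $\mdim\Xc\leq2\rho(\Xc)$.
\end{theorem}

A single periodic divisor shows that equality can fail. The reverse inequality holds once the family is allowed to move a little.

\begin{theorem}\label{T:lower}
Let $\Xc$ and $\Yc$ be compact $\Gamma$-invariant subsets of $\Dc$ such that:
\begin{itemize}
\item[(i)] $\Xc\subset\Mc_d$ for some $d>0$;
\item[(ii)] for some neighborhood $\Uc$ of $\Xc$ in $\Dc$, the set $\Yc$ contains every divisor whose $\Gamma$-orbit lies in $\Uc$.
\end{itemize}
Then $\mdim\Yc\geq2\rho(\Xc)$.
\end{theorem}

\subsection{Organization of the article}

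Section \ref{S:reduction} derives Theorems \ref{T:formula}, \ref{T:growth} and \ref{T:threshold} from the two estimates for families. The plan of deforming a given object, after a slight rescaling that creates room in the constraint, is the one used for Brody curves in \cite{MT}.

Two preparatory sections follow. Section \ref{S:equations} compares divisors with their equations. Section \ref{S:count} constructs large families of entire functions that are bounded with respect to a degenerate weight. The $L^2$-method gives no such uniform bound, and we obtain it from the Gaussian correlation inequality and a lemma of Sauer-Shelah type.

Theorem \ref{T:upper} is proved in Section \ref{S:upper}, by sampling a normalized equation on lattices that move with the divisor. The link between sampling densities and the Monge-Amp\`ere measure of the weight goes back to Landau \cite{La}, Seip \cite{S} and Lindholm \cite{Li}. Theorem \ref{T:lower} is proved in Section \ref{S:lower}.

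\section{Estimates for families imply the formulas}\label{S:reduction}

Unless stated otherwise, constants $C,C_0,C_1,\ldots$ depend only on $n$, $d$ and $\kappa$. Let $Z\in\Mc_d$ and $r\geq1$. Since $\sigma_Z(B(x,r))\leq Cr^{2n}$, we have
\begin{equation}\label{e:theta}
0\leq\theta_{Z,r}\leq C_0I,\qquad|\nabla^j\theta_{Z,r}|\leq C(j)\,r^{-j}.
\end{equation}
To an equation $f$ of $Z$ we attach the smooth plurisubharmonic (psh) {\it weights}
$$u_{f,r}=\log|f|*\kappa_r,\qquad u_f=u_{f,1}.$$
Then $dd^cu_{f,r}=\theta_{Z,r}$ and $\Delta u_{f,r}=2\pi\tr\theta_{Z,r}$. Since $\log|f|$ is subharmonic and $\Delta u_f\leq C$,
\begin{equation}\label{e:weights}
\log|f|\leq u_f\leq u_{f,r}\leq u_f*\kappa_r\leq u_f+Cr^2.
\end{equation}
Multiplying $f$ by a zero-free holomorphic function $h$ adds $\log|h|$ to all these functions.

Recall that the Lelong ratio $\nu_x(t)=\sigma_Z(B(x,t))/(v_{n-1}t^{2n-2})$ is nondecreasing in $t$ and tends to the multiplicity of $Z$ at $x$ as $t\to0$ \cite[Chapter III]{D2}. In particular the image $t\cdot Z$ of $Z$ under $z\mapsto tz$ lies in $\Mc_d$ for $t\geq1$.

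\begin{lemma}\label{L:density}
\begin{itemize}
\item[(i)] For $Z\in\Mc_d$ and $1\leq r\leq L$,
$$\Big|\int_{Q_L}(\det\theta_{Z,r}-\det\theta_{Z,1})\,dV\Big|\leq CrL^{2n-1}.$$
\item[(ii)] The limit in Definition \ref{D:rho} exists and is independent of $\kappa$.
\item[(iii)] If $\Xc$ is $\C^n$-invariant and $t\geq1$, then $\rho(t\cdot\Xc)=t^{-2n}\rho(\Xc)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\theta_{Z,r}^n-\theta_{Z,1}^n=dd^c\big((u_{f,r}-u_f)S\big)$, where $S=\sum_j\theta_{Z,r}^j\wedge\theta_{Z,1}^{n-1-j}$ is closed and bounded. Integrate this against a cut-off function that equals $1$ on $Q_L$, vanishes at distance $r$ from $Q_L$, and has second derivatives $O(r^{-2})$. Then (i) follows from \eqref{e:theta} and \eqref{e:weights}.

Let $m(L)$ be the supremum in Definition \ref{D:rho}. Covering $Q_L$ by $\Gamma$-translates of $Q_{L_0}$ gives $\limsup_Lm(L)\leq m(L_0)$ for each integer $L_0\geq1$, so the limit exists. As in \eqref{e:weights}, the weights given by two kernels differ by a bounded function. The proof of (i) then shows that the two limits agree. Finally, (iii) follows from (i) and the identity $\theta_{t\cdot Z,t}(tx)=t^{-2}\theta_{Z,1}(x)$.
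\end{proof}

\begin{lemma}\label{L:cone}
Suppose that $\nu_x$ is constant on an interval $(s,1)$, $0<s<1$. Then every irreducible component of $Z$ that meets $B(x,1)$ is a cone with vertex $x$, and the constant is the multiplicity of $Z$ at $x$.
\end{lemma}

\begin{proof}
By the Lelong-Jensen formula, $(dd^c\log|z-x|)^{n-1}$ vanishes on the regular part of $Z$ in the shell $\{s<|z-x|<1\}$. This means that the Euler vector field centered at $x$ is tangent to $Z$ there. As $n\geq2$, an irreducible component that meets $B(x,1)$ is connected and unbounded, so it meets the shell. By analytic continuation the Euler field is tangent to the whole component, which is therefore a cone. Hence $\nu_x$ is constant on $(0,1)$.
\end{proof}

In the rest of this section we assume Theorems \ref{T:upper} and \ref{T:lower}. The latter will be used in the following form.

\begin{proposition}\label{P:room}
Let $\Xc\subset\Dc$ be compact and $\C^n$-invariant, with $\sigma_Z(\overline B(0,1))<d$ for all $Z\in\Xc$. Then $\mdim\Mc_d\geq2\rho(\Xc)$.
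\end{proposition}

\begin{proof}
The function $(Z,x)\mapsto\sigma_Z(\overline B(x,1))$ is upper semicontinuous. So the set $\Uc$ of divisors with $\sigma_Z(\overline B(x,1))<d$ for all $x\in Q_1$ is an open neighborhood of $\Xc$. A divisor whose $\Gamma$-orbit lies in $\Uc$ belongs to $\Mc_d$. Apply Theorem \ref{T:lower} with $\Yc=\Mc_d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:formula}]
Let $0<s<1$ and $Z\in\Mc_d$. If $\sigma_Z(\overline B(0,s))\geq ds^{2n-2}$, then $\nu_0=d/v_{n-1}$ on $(s,1)$. By Lemma \ref{L:cone} this number is an integer, contrary to the hypothesis. Hence Proposition \ref{P:room} applies to $\Xc=s^{-1}\cdot\Mc_d$, and Lemma \ref{L:density} gives $\mdim\Mc_d\geq2s^{2n}\rho(\Mc_d)$. Let $s\to1$. The opposite inequality is Theorem \ref{T:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:growth}]
For $Z\in\Mc_d$ the average of $\tr\theta_{Z,r}$ on any unit ball is at most $d/v_n$. By \eqref{e:theta}, $\tr\theta_{Z,r}\leq d/v_n+C/r$ everywhere. We use $\det\theta\leq(\tr\theta/n)^n$ and Lemma \ref{L:density}(i), and let $r\to\infty$. This gives $\rho(\Mc_d)\leq(d/(nv_n))^n$. Since $nv_n=\pi^n/(n-1)!$, Theorem \ref{T:upper} yields the upper bound.

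For $\lambda\geq1$ let $Z_\lambda$ be the sum of the hyperplanes $\{z_j=p\}$, where $1\leq j\leq n$ and $p\in\lambda^{-1/2}\Z[i]$. The matrix $\theta_{Z_\lambda,1}$ is diagonal. Its $j$-th entry is a periodic function of $z_j$ alone, with mean $\lambda$. So the compact set of translates of $Z_\lambda$ has density $\lambda^n$. Moreover
$$\sigma_{Z_\lambda}(\overline B(x,1))=\sum_{j=1}^n\sum_p\psi(p-x_j),\qquad\psi(\zeta)=v_{n-1}(1-|\zeta|^2)_+^{n-1}.$$
The function $\psi$ has integral $v_n$. Its Fourier transform is a multiple of the Bessel quotient $|\xi|^{-n}J_n(2\pi|\xi|)$, hence is $O(|\xi|^{-n-1/2})$. As $n+\frac12>2$, Poisson summation gives
$$\sigma_{Z_\lambda}(\overline B(x,1))=nv_n\lambda\big(1+O(\lambda^{-(2n+1)/4})\big),$$
uniformly in $x$. For large $d$, Proposition \ref{P:room} therefore applies with $\lambda=\frac d{nv_n}(1-cd^{-(2n+1)/4})$, where $c$ depends only on $n$. This proves the lower bound for large $d$. For the remaining $d$ it is trivial after enlarging the constant.
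\end{proof}

\begin{proof}[Proof of Theorem \ref{T:threshold}]
Let $d\leq v_{n-1}$ and $Z\in\Mc_d$. At each point $x$ of $Z$ we have $\nu_x=1$ on $(0,1)$. By Lemma \ref{L:cone}, $Z$ coincides in $B(x,1)$ with a cone of multiplicity one, that is, with a hyperplane. So $Z$ is a union of disjoint, hence parallel, hyperplanes, and $\theta_{Z,1}$ has rank at most $1$. Thus $\rho(\Mc_d)=0$, and $\mdim\Mc_d=0$ by Theorem \ref{T:upper}.

Let $d>v_{n-1}$. Choose a smooth ample divisor $D$ on the abelian variety $\C^n/\Gamma$, and let $\Xc$ be the set of translates of its lift. Then $\rho(\Xc)=D^n/n!>0$. Since $D$ is a compact submanifold, its volume in any closed ball of radius $1/t$ is at most $(v_{n-1}+o(1))t^{2-2n}$ as $t\to\infty$. So Proposition \ref{P:room} applies to $t\cdot\Xc$ for large $t$.
\end{proof}

\section{Divisors and their equations}\label{S:equations}

For a Hermitian matrix $A$ put $q_A(z)=\frac\pi2\sum A_{jk}z_j\bar z_k$, so that $dd^cq_A=A$. We will use the following standard fact \cite[Chapters 3 and 4]{Ho2}. If holomorphic functions $F_j$ converge locally uniformly on a domain to $F\not\equiv0$, then $\log|F_j|\to\log|F|$ in $L^2_{loc}$. The first two lemmas are also classical.

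\begin{lemma}\label{L:potential}
Let $T$ be a positive closed $(1,1)$-current on $B(0,3R)$ whose trace measure has mass at most $aR^{2n}$. Then $T=dd^cv$ on $B(0,2R)$, where
$$\Big(R^{-2n}\int_{B(0,2R)}v^2\,dV\Big)^{1/2}\leq CaR^2.$$
If $T$ is smooth and $T\leq aI$, then also $|v|\leq CaR^2$ on $B(0,R)$. Here $C$ depends only on $n$.
\end{lemma}

\begin{proof}
By scaling we may take $R=a=1$. Let $w$ be the Newton potential with $\Delta w=2\pi\sigma_T$. As $T$ is closed, $\Delta T=2\pi\,dd^c\sigma_T$. So the closed form $T-dd^cw$ has harmonic coefficients. They are bounded as distributions, hence bounded with all their derivatives on smaller balls. The $dd^c$-lemma for smooth forms now gives a psh potential $v$ of $T$ that is bounded in $L^1(B(0,5/2))$, and hence in $L^2(B(0,2))$. If in addition $\Delta v$ is bounded, then $v$ is bounded on $B(0,1)$.
\end{proof}

\begin{lemma}\label{L:compact}
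The set $\Mc_d$ is compact. If $\Div f_j\to\Div f$ in $\Mc_d$, then there are zero-free holomorphic functions $h_j$, defined on balls that exhaust $\C^n$, such that $h_jf_j\to f$ locally uniformly.
\end{lemma}

\begin{proof}
A sequence in $\Mc_d$ has locally bounded mass. Suppose that it converges to a current $T$, and fix $R\geq1$. By Lemma \ref{L:potential} its terms have equations $F_j$ on $B(0,2R)$ with $\log|F_j|$ bounded in $L^2$. These form a normal family. Every limit $F$ is nonzero and satisfies $\Div F=T$ on $B(0,2R)$. So $T$ is a divisor, and it lies in $\Mc_d$ because the mass of an open ball is lower semicontinuous. If $T=\Div f$, then every limit $F$ is $f$ times a zero-free function. A diagonal argument in $R$ gives the second assertion.
\end{proof}

On balls much smaller than $r$ the weight $u_{f,r}$ is almost Gaussian.

\begin{lemma}\label{L:quadratic}
Let $Z=\Div f\in\Mc_d$, let $b,r\geq1$, and let $A=\theta_{Z,r}(x')$ with $|x'-x|\leq b$. There is a holomorphic function $h$ on $B(x,b)$ such that
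$$|u_{f,r}(z)-\operatorname{Re}h(z)-q_A(z-x)|\leq Cb^3/r\qquad\text{on }B(x,b).$$
\end{lemma}

\begin{proof}
By \eqref{e:theta} we have $0\leq\theta_{Z,r}-A+aI\leq2aI$ on $B(x,3b)$, with $a=Cb/r$. By Lemma \ref{L:potential}, $\theta_{Z,r}-A$ has a potential of size $O(b^3/r)$ on $B(x,b)$. It differs from $u_{f,r}-q_A(\cdot-x)$ by a pluriharmonic function.
\end{proof}

Next we show that a perturbation of the equation which is small relative to $e^{u_f}$ moves the divisor only a little.

\begin{lemma}\label{L:stable}
For every $\varepsilon>0$ there is $\delta\in(0,1/2)$ with the following property. Let $\Div f\in\Mc_d$ and $x\in\C^n$, and let $s$ be holomorphic on $B(x,1/\delta)$ with $|s|\leq\delta e^{u_f}$. Then:
\begin{itemize}
\item[(i)] $\int_{B(x,1)}\big|\log|f+s|-\log|f|\big|\,dV<\varepsilon$;
\item[(ii)] $\dist(\tau_x\Div f,\tau_xZ')<\varepsilon$ for each $Z'\in\Dc$ that has the equation $f+s$ on $B(x,1/\delta)$.
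\end{itemize}
\end{lemma}

\begin{proof}
We may take $x=0$. Consider counterexamples $f_j,s_j$ with $\delta_j\to0$. The statement does not change when $f_j$ and $s_j$ are multiplied by the same zero-free function. By Lemma \ref{L:compact}, after passing to a subsequence we may assume that $f_j\to f\not\equiv0$ locally uniformly. Then the $u_{f_j}$ are locally bounded above, so $s_j\to0$ locally uniformly. Both $\log|f_j|$ and $\log|f_j+s_j|$ tend to $\log|f|$ in $L^1_{loc}(\C^n)$. Hence (i) and (ii) hold for large $j$, a contradiction.
\end{proof}

The converse requires a normalization at one point. By \eqref{e:weights} we have $(u_f-\log|f|)*\kappa\leq C$. So there is $c_0>0$ such that, for $\Div f\in\Mc_d$, every unit ball contains a point $p$ with
\begin{equation}\label{e:large}
|f(p)|\geq c_0e^{u_f(p)}.
\end{equation}
Fix $\delta_0\leq c_0/2$ for which Lemma \ref{L:stable} holds with $\varepsilon=1$.

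\begin{lemma}\label{L:rigid}
For all $\gamma,\ell>0$ there is $\varepsilon>0$ with the following property. Let $\Div f\in\Mc_d$ and $a\in\Gamma$, and let $s,s'$ be entire functions such that:
\begin{itemize}
\item[(i)] $|s|,|s'|\leq\delta_0e^{u_f}$ on $\C^n$;
\item[(ii)] $s(p)=s'(p)$ at a point $p\in a+Q_\ell$ that satisfies \eqref{e:large};
\item[(iii)] $\dist\big(\tau_a\Div(f+s),\tau_a\Div(f+s')\big)<\varepsilon$.
\end{itemize}
Then $|s-s'|\leq\gamma e^{u_f}$ on $a+Q_\ell$.
\end{lemma}

\begin{proof}
Take $a=0$ and consider counterexamples with $\varepsilon_j\to0$. By Lemma \ref{L:compact} and Montel's theorem we may assume that $f_j,u_{f_j},s_j,s_j'$ converge locally uniformly to $f,u_f,s,s'$, and that $p_j\to p$. The limits satisfy (i) and (ii), and $s\neq s'$. The entire functions $F=f+s$ and $F'=f+s'$ satisfy $F(p)=F'(p)\neq0$ and have the same divisor. So $\log|F'/F|$ is pluriharmonic on $\C^n$. By Lemma \ref{L:stable}(i) its $L^1$-norm on every unit ball is at most $2$. It is therefore bounded, and $F'/F$ is constant. Evaluating at $p$ gives $F'=F$, a contradiction.
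\end{proof}

\section{Counting bounded entire functions}\label{S:count}

For a weight $u$ let $H(u)$ be the Hilbert space of entire functions with $\|s\|^2=\int|s|^2e^{-2u}\,dV<\infty$. Given an integer $\ell$, a {\it cell} is a cube $P=a+Q_\ell$ with $a\in\ell\Gamma$. Its center is denoted by $x_P$. In this section we first prescribe the expected number of linear data on functions in $H(u_{f,r})$. We then show that almost all of these data can be prescribed on functions satisfying a uniform pointwise bound.

We need the $L^2$-estimate of H\"ormander \cite{Ho1} for semipositive weights; see \cite[Theorem 5.1]{D1} or \cite[Theorem 3.2]{CMN}.

\begin{theorem}\label{T:l2}
Let $\varphi$ be smooth and psh on $\C^n$. Let $g=\sum g_j\,d\bar z_j$ be smooth, compactly supported and $\dbar$-closed. Assume that $(\partial^2\varphi/\partial z_j\partial\bar z_k)\geq\lambda I$ on the support of $g$, where $\lambda>0$. Then $g=\dbar v$ for a function $v$ with
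$$\int|v|^2e^{-\varphi}\,dV\leq\frac1\lambda\int\sum_j|g_j|^2e^{-\varphi}\,dV.$$
\end{theorem}

In the next proof we correct cut-off monomials, as in the construction of peak sections \cite{Ti}. The proof of \cite[Theorem 3.1]{CMN} uses such monomials at one point to find the order of growth of a dimension when the curvature is only semipositive. To reach the sharp constant we do this on an almost full packing by ellipsoids.

\begin{proposition}\label{P:jets}
Let $0<\eta<1/4$. There are an integer $\ell\geq1/\eta$ and a number $r\geq1$ with the following property. Let $Z=\Div f\in\Mc_d$, put $u=u_{f,r}$, and let $L$ be a positive multiple of $\ell$. Then there are linear maps $J:H(u)\to\C^N$ and $R:\C^N\to H(u)$ such that:
\begin{itemize}
\item[(i)] $N\geq\int_{Q_L}\det\theta_{Z,r}\,dV-C\eta L^{2n}$;
\item[(ii)] $JR$ is the identity and $\|R\|\leq4$;
\item[(iii)] each coordinate of $Js$ has modulus at most $2\ell^n\sup_{Q_L}|s|e^{-u}$.
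\end{itemize}
\end{proposition}

\begin{proof}
We choose large numbers $a$, $\ell$, $r$ in this order. By Vitali's theorem, finitely many disjoint balls in $Q_1$ have total volume at least $1-\eta$. Repeat them periodically and dilate by $a$. This gives a packing of $\C^n$ whose smallest radius tends to infinity with $a$.

Call a cell $P\subset Q_L$ {\it good} if $A_P:=\theta_{Z,r}(x_P)\geq\eta I$. For such a cell take linear coordinates $w$ with $q_{A_P}=\frac\pi2|w|^2$. Place the packing in these coordinates and keep the balls contained in $P$. In the original coordinates they are disjoint ellipsoids. Since $\eta I\leq A_P\leq C_0I$, they fill a proportion at least $1-2\eta$ of $P$ when $\ell$ is large.

Let $E$ be one of these ellipsoids. Translate $w$ so that $E=\{|w|<t\}$. For large $r$, \eqref{e:theta} and Lemma \ref{L:quadratic} give $\theta_{Z,r}\geq\frac\eta2I$ on $E$, and a holomorphic function $h_E$ with
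\begin{equation}\label{e:gauss}
\big|u-\operatorname{Re}h_E-\tfrac\pi2|w|^2\big|\leq\tfrac12\qquad\text{on }E.
\end{equation}
Consider the monomials
$$e_{E,\alpha}=\big(\pi^{|\alpha|}\det A_P/\alpha!\big)^{1/2}w^\alpha,\qquad|\alpha|\leq(1-2\eta)\pi t^2.$$
They are orthonormal for $e^{-\pi|w|^2}dV(z)$, and orthogonal for every measure that is radial in $w$. Their number is at least
$$\big((1-2\eta)\pi t^2\big)^n/n!=(1-2\eta)^n\det A_P\,\vol(E).$$
Let $N$ be the total number of pairs $(E,\alpha)$. A cell that is not good has $\det A_P\leq C_0^{n-1}\eta$. On every cell $|\det\theta_{Z,r}-\det A_P|\leq C\ell/r$. So (i) holds for large $r$.

For the probability measure $|e_{E,\alpha}|^2e^{-\pi|w|^2}dV$, the variable $\pi|w|^2$ has mean and variance $|\alpha|+n$. By Chebyshev's inequality the set $\{|w|^2>(1-\eta)t^2\}$ has measure at most some $\mu=\mu(a)$, where $\mu\to0$ as $a\to\infty$. Let $\chi_E$ be a cut-off function with values in $[0,1]$ and compact support in $E$, radial in $w$, and equal to $1$ on $\{|w|^2\leq(1-\eta)t^2\}$. For large $a$ we can arrange $|\nabla\chi_E|\leq1$. For $\xi\in\C^N$ and $s\in L^2(e^{-2u}dV)$ put
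$$G\xi=\sum_{E,\alpha}\xi_{E,\alpha}\,\chi_E\,e^{h_E}e_{E,\alpha},\qquad
(Js)_{E,\alpha}=\int_Es\,e^{-h_E}\,\overline{e_{E,\alpha}}\;e^{-\pi|w|^2}\,dV.$$
The ellipsoids are disjoint, so \eqref{e:gauss} and orthogonality give
$$\|G\|\leq2,\qquad\|J\|\leq2,\qquad\|\dbar G\xi\|\leq2\sqrt\mu\,|\xi|.$$
They also show that $JG$ is diagonal with entries in $[1-\mu,1]$. The Cauchy-Schwarz inequality gives (iii).

Let $\Pi$ be the orthogonal projection onto $H(u)$. The Levi form of $2u$ is $\pi\theta_{Z,r}$, which is at least $\eta I$ on the ellipsoids. Theorem \ref{T:l2} yields $\|G-\Pi G\|\leq2\sqrt{\mu/\eta}$. Hence
$$\|J\Pi G-I\|\leq\mu+4\sqrt{\mu/\eta}\leq\tfrac12$$
for large $a$, and $R=\Pi G(J\Pi G)^{-1}$ satisfies (ii).
\end{proof}

Since $u$ may degenerate, we have no decay estimate for the functions produced by $R$. A priori, data of size $1$ could give a function whose weighted supremum is of order $\sqrt N$. Two facts about convex sets remove this difficulty. The first is the Gaussian correlation inequality.

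\begin{theorem}[Royen \cite{R}]\label{T:gci}
If $\mathbf P$ is a centered Gaussian measure on $\R^m$ and $K_1,K_2$ are closed convex sets symmetric about the origin, then $\mathbf P(K_1\cap K_2)\geq\mathbf P(K_1)\mathbf P(K_2)$.
\end{theorem}

The second is a volume version of the Sauer-Shelah lemma. Results of this kind are due to Elton \cite{E} and to Rudelson and Vershynin \cite{RV}, among others. We include a proof of the version we need. For $S\subset\{1,\ldots,m\}$ let $\pi_S:\R^m\to\R^S$ be the coordinate projection.

\begin{lemma}\label{L:cube}
For all $c,D>0$ and $\eta\in(0,1)$ there is $t>0$ such that the following holds for every $m\geq1$. If $K\subset[-D,D]^m$ is compact and convex and $\vol K\geq c^m$, then $\pi_S(K)$ contains a translate of $[0,t]^S$ for some $S$ with $|S|\geq(1-\eta)m$.
\end{lemma}

\begin{proof}
Put $K_S=\{y\in\R^S:y+[0,t]^S\subset\pi_S(K)\}$, and give the point $\R^\emptyset$ volume $1$. We claim that every compact convex set $K\subset\R^m$ satisfies
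\begin{equation}\label{e:sauer}
\vol K\leq\sum_St^{m-|S|}\vol K_S.
\end{equation}
This is clear for $m=0$. For $m\geq1$ let $K'$ be the projection of $K$ to $\R^{m-1}$, and let $K^h=\{x:\{x\}\times[h,h+t]\subset K\}$. These sets are convex. The fibers of $K\to K'$ are intervals, so
$$\vol K\leq t\vol K'+\int_\R\vol K^h\,dh.$$
For $S\subset\{1,\ldots,m-1\}$ we have $K'_S=K_S$ and $(K^h)_S\times\{h\}\subset K_{S\cup\{m\}}$. So \eqref{e:sauer} follows by induction.

If $t\leq2D$ and $K_S$ is empty whenever $|S|\geq(1-\eta)m$, then \eqref{e:sauer} gives $c^m\leq(4D)^m(t/2D)^{\eta m}$. This is false for small $t$, independently of $m$.
\end{proof}

We can now state the main result of this section. We identify $\C^N$ with $\R^{2N}$.

\begin{theorem}\label{T:bounded}
In the setting of Proposition \ref{P:jets} there is $t>0$, independent of $f$ and $L$, with the following property. There are a set $S\subset\{1,\ldots,2N\}$ with $|S|\geq2(1-\eta)N$, a translate $Y$ of $[0,t]^S$, and a continuous map $y\mapsto s_y$ from $Y$ to $H(u)$, such that
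$$\pi_S(Js_y)=y\qquad\text{and}\qquad|s_y|\leq C_1e^u\ \text{ on }\C^n.$$
\end{theorem}

\begin{proof}
We may assume $N\geq1$. By \eqref{e:theta} and Lemma \ref{L:potential}, on each unit ball $u$ is pluriharmonic up to an error bounded by $C$. So the submean inequality gives
\begin{equation}\label{e:submean}
|s(x)|^2e^{-2u(x)}\leq C\int_{B(x,1)}|s|^2e^{-2u}\,dV,\qquad s\in H(u).
\end{equation}
Let $\xi\in\C^N$ be Gaussian with density $\pi^{-N}e^{-|\xi|^2}$. For $a\in\Gamma$ put
$$X_a(\xi)=\int_{B(a,2n)}|R\xi|^2e^{-2u}\,dV,\qquad m_a=\mathbf EX_a.$$
The expectation of $|R\xi(x)|^2e^{-2u(x)}$ is the squared norm of the linear form $\xi\mapsto R\xi(x)e^{-u(x)}$. It is at most $C$ by \eqref{e:submean} and $\|R\|\leq4$. So $m_a\leq C_2/2$ for some constant $C_2$. The balls $B(a,2n)$ have bounded overlap, so
$$\sum_am_a\leq C\,\mathbf E\|R\xi\|^2\leq CN.$$

The sets $\{X_a\leq C_2\}$ are closed, convex and symmetric. Let $K$ be their intersection over all $a\in\Gamma$. The Gaussian density is at most $1$. By Theorem \ref{T:gci} and Markov's inequality,
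$$\vol K\geq\mathbf P(K)\geq\prod_a\Big(1-\frac{m_a}{C_2}\Big)\geq\exp\Big(-\frac2{C_2}\sum_am_a\Big)\geq e^{-CN}.$$
Every unit ball lies in some $B(a,2n)$. So \eqref{e:submean} gives $|R\xi|\leq C_1e^u$ on $\C^n$ for $\xi\in K$. As $\xi=JR\xi$, Proposition \ref{P:jets}(iii) shows that $K\subset[-D,D]^{2N}$ with $D=2\ell^nC_1$.

Lemma \ref{L:cube} now provides $t$, $S$ and a cube $Y\subset\pi_S(K)$. Lift the vertices of $Y$ to $K$ and interpolate multi-affinely. By convexity this gives a continuous map $\xi:Y\to K$ with $\pi_S(\xi(y))=y$. Take $s_y=R\xi(y)$.
\end{proof}

\section{The upper estimate for invariant families}\label{S:upper}

This section proves Theorem \ref{T:upper}. Fix $0<\eta<1$. For a Hermitian matrix $A$ with $0\leq A\leq C_0I$, let $M_A$ be the positive Hermitian matrix such that $\frac\pi2|M_Az|^2=q_{A+\eta I}(z)$. It depends continuously on $A$. The lattice $\Lambda_A=M_A^{-1}\Gamma$ has $\det(A+\eta I)$ points per unit volume. Put $\Lambda_*=\Lambda_{C_0I}$.

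\begin{lemma}\label{L:sampling}
There is $b=b(\eta)\geq1$ with the following property. Let $0\leq A\leq C_0I$, and let $\Lambda$ be a translate of $\Lambda_A$ or of $\Lambda_*$. If $G$ is holomorphic on $B(0,b)$ and vanishes on $\Lambda\cap B(0,b)$, then
$$|G(0)|\leq\frac1{20}\sup_{B(0,b)}|G|e^{-q_A}.$$
\end{lemma}

\begin{proof}
Suppose that this fails for a sequence $b\to\infty$, and normalize the supremum to be $1$. The matrices $A$ and the translated lattices range over compact sets. By Montel's theorem we get a matrix $A$ and an entire function $G$ with $G(0)\neq0$ and $|G|\leq e^{q_A}$. It vanishes on a translate of $\Lambda_{A'}$, where $A'=A$ or $A'=C_0I$.

In the coordinates $w=M_{A'}z$ we have $|G|\leq e^{\beta\pi|w|^2/2}$ with $\beta=C_0/(C_0+\eta)<1$, and $G$ vanishes on a product of $n$ translates of $\Z[i]$. By Jensen's formula, an entire function of one variable which is $O(e^{\beta\pi|\zeta|^2/2})$ and vanishes on a translate of $\Z[i]$ is zero. Applying this to each variable in turn gives $G\equiv0$, a contradiction.
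\end{proof}

\begin{proof}[Proof of Theorem \ref{T:upper}]
Fix $\varepsilon>0$. Let $\ell\geq b$ be a large integer, depending on $\eta$. Let $r$ be a multiple of $\ell$, which will tend to infinity. Set
$$L=r^4,\qquad Q^+=[-r^3,L+r^3]^{2n},\qquad B=B(0,10nL).$$
The cube $Q^+$ is a union of cells and lies in $\frac13B$. We will construct an $\varepsilon$-embedding $\Psi$ of $(\Xc,\dist_L)$.

\smallskip
\noindent{\it Step 1: normalized equations.}
Let $Z=\Div f\in\Xc$. Let $\operatorname{Re}h$ be the orthogonal projection of $\log|f|$ onto the pluriharmonic functions in $L^2(B)$, and put $F_Z=fe^{-h}$. This equation of $Z$ on $B$ is determined by $Z$ up to a constant of modulus $1$. Put $u_Z=\log|F_Z|*\kappa_r$. On $\frac23B$ the inequalities \eqref{e:weights} and the lemmas of Section \ref{S:equations} apply to $F_Z$, since they are unaffected by zero-free factors.

If $Z_j\to Z$, Lemma \ref{L:compact} gives equations that converge uniformly near $\overline B$. Their logarithms, and hence the projections of these, converge in $L^2(B)$. So $F_{Z_j}\to F_Z$ locally uniformly on $B$ for a suitable choice of the constants, and $u_{Z_j}\to u_Z$ with all derivatives near $Q^+$.

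Among the potentials of $Z$ on $B$, the function $\log|F_Z|$ has the least $L^2$-norm. By Lemma \ref{L:potential} its root mean square is at most $CL^2$. As $\Delta u_Z$ is bounded, it follows that $|u_Z|\leq CL^2$ on $\frac12B$. Interior estimates on balls of radius $r$, together with \eqref{e:theta}, now give
\begin{equation}\label{e:jets}
|\nabla^{10}u_Z|\leq CL^2r^{-10}=Cr^{-2}\qquad\text{on }Q^+.
\end{equation}

\smallskip
\noindent{\it Step 2: the map $\Psi$.}
Let $j(Z)$ be the list of the $9$-jets of $u_Z$ at the centers of the cells $P\subset Q^+$. It determines the matrices $A_P=\theta_{Z,r}(x_P)$. Let $v(Z)$ be the complex vector with the following two kinds of coordinates:
\begin{itemize}
\item[(a)] for each cell $P\subset Q^+$ and each $k\in\Gamma$, the number $\chi_P(p)F_Z(p)$, where $p=x_P+M_{A_P}^{-1}k$ and $\chi_P$ is the Euclidean distance to $\C^n\setminus P$ (this number is $0$ if $p\notin P$);
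\item[(b)] the numbers $F_Z(p)$, for the points $p\in\Lambda_*\cap Q^+$ within distance $2b$ of the boundary of a cell.
\end{itemize}
Only finitely many indices $k$ can give a nonzero coordinate, so $v(Z)$ lies in a fixed finite-dimensional space. It is defined up to a constant of modulus $1$. By Step 1 the map
$$\Psi(Z)=\big(j(Z),\ v(Z)\otimes\overline{v(Z)}\big)$$
is well defined and continuous on $\Xc$.

A cell $P$ contributes at most $\det(A_P+\eta I)\ell^{2n}+C(\eta)\ell^{2n-1}$ nonzero coordinates to $v(Z)$. If $\ell$ and then $r$ are large, this is at most $\int_P\det\theta_{Z,r}\,dV+C\eta\ell^{2n}$. We sum over the cells and apply Lemma \ref{L:density} to $Q^+$, which is a $\Gamma$-translate of $Q_{L+2r^3}$. For large $r$, every $v(Z)$ then has at most $(\rho(\Xc)+C\eta)L^{2n}$ nonzero coordinates. The list $j(Z)$ has at most $C(L/\ell)^{2n}\leq\eta L^{2n}$ real entries. So $\Psi(\Xc)$ lies in the image of a finite union of linear spaces under a polynomial map, and
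\begin{equation}\label{e:dim}
\dim\Psi(\Xc)\leq(2\rho(\Xc)+C\eta)L^{2n}.
\end{equation}

\smallskip
\noindent{\it Step 3: the fibers of $\Psi$.}
Suppose that $\Psi(Z)=\Psi(Z')$. Choose the constants so that $v(Z)=v(Z')$, and put $G=F_{Z'}-F_Z$. The two divisors have the same matrices $A_P$. So $G$ vanishes at the points of $x_P+\Lambda_{A_P}$ in the interior of each cell $P$, and at the points in (b). By \eqref{e:jets} and Taylor's formula, $|u_Z-u_{Z'}|\leq1$ on $Q^+$ for large $r$. By \eqref{e:weights} the function $W=|G|e^{-u_Z}$ is then at most $4$ on $Q^+$.

Let $B(x,b)\subset Q^+$, and let $P$ be a cell containing $x$. Either this ball lies in the interior of $P$, or it lies within distance $2b$ of $\partial P$. In both cases $G$ vanishes on its intersection with a translate of $\Lambda_{A_P}$ or of $\Lambda_*$. For large $r$, Lemma \ref{L:quadratic}, used with the radius $2n\ell$, gives a holomorphic function $h$ with $|u_Z-\operatorname{Re}h-q_{A_P}(\cdot-x)|\leq1$ on $B(x,b)$. Applying Lemma \ref{L:sampling} to $Ge^{-h}$, we obtain
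$$W(x)\leq\frac{e^2}{20}\sup_{B(x,b)}W\leq\frac12\sup_{B(x,b)}W.$$

By iteration, $W\leq8\cdot2^{-r^3/(2b)}$ at all points at distance less than $r^3/2$ from $Q_L$. At these points \eqref{e:weights} gives
$$|G|\leq8\cdot2^{-r^3/(2b)}\,e^{Cr^2}\,e^{u_{F_Z}}.$$
The coefficient of $e^{u_{F_Z}}$ tends to $0$ as $r\to\infty$. By Lemma \ref{L:stable}(ii), $\dist_L(Z,Z')<\varepsilon/2$ for large $r$, uniformly in $Z$ and $Z'$.

Thus $\Psi$ is an $\varepsilon$-embedding, and \eqref{e:dim} bounds $\Widim_\varepsilon(\Xc,\dist_L)$ along a sequence $L\to\infty$. Letting $\varepsilon\to0$ and $\eta\to0$ completes the proof.
\end{proof}

\section{The lower estimate for invariant families}\label{S:lower}

It remains to prove Theorem \ref{T:lower}. We use a consequence of Lebesgue's covering theorem (see \cite{G,LW}): for the distance given by the maximum norm,
\begin{equation}\label{e:lebesgue}
\Widim_t\big([0,t]^m\big)=m.
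\end{equation}

\begin{proof}[Proof of Theorem \ref{T:lower}]
As $\Xc$ is compact, $\Uc$ contains all divisors within some positive distance of $\Xc$. By Lemma \ref{L:stable}(ii) there is $\delta\in(0,\delta_0]$ such that
\begin{equation}\label{e:inY}
\Div f\in\Xc,\quad s\text{ entire},\quad|s|\leq\delta e^{u_f}\quad\Longrightarrow\quad\Div(f+s)\in\Yc.
\end{equation}
Fix $0<\eta<1/4$. Let $\ell$, $r$ and $t$ be given by Proposition \ref{P:jets} and Theorem \ref{T:bounded}. By \eqref{e:weights} there is $c>0$, depending on $r$ and $\delta$, such that $cC_1e^{u_{f,r}}\leq\delta e^{u_f}$ whenever $\Div f\in\Xc$. Let $\varepsilon$ be given by Lemma \ref{L:rigid} for $\ell$ and $\gamma=ct/(4\ell^n)$. None of these numbers depends on $L$.

Let $L$ be a large multiple of $\ell$. By Lemma \ref{L:density} there is $Z=\Div f\in\Xc$ with
$$\int_{Q_L}\det\theta_{Z,r}\,dV\geq(\rho(\Xc)-\eta)L^{2n}.$$
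Theorem \ref{T:bounded} gives a cube $Y$ of side $t$ and functions $s_y$, $y\in Y$, where
$$\dim Y\geq2(1-\eta)N\geq(2\rho(\Xc)-C\eta)L^{2n}.$$
By \eqref{e:inY} the divisors $Z_y=\Div(f+cs_y)$ lie in $\Yc$. They depend continuously on $y$. In each cell $P\subset Q_L$ choose a point $p_P$ that satisfies \eqref{e:large}.

Let $g$ be any $\varepsilon$-embedding of $(\Yc,\dist_L)$, and consider the continuous map
$$\Phi(y)=\big(g(Z_y),\ (s_y(p_P))_{P\subset Q_L}\big),\qquad y\in Y.$$
Suppose that $\Phi(y)=\Phi(y')$. Then $\dist_L(Z_y,Z_{y'})<\varepsilon$, and Lemma \ref{L:rigid} applies to $cs_y$ and $cs_{y'}$ on each cell. Hence
$$c\,|s_y-s_{y'}|\leq\gamma e^{u_f}\leq\gamma e^{u_{f,r}}\qquad\text{on }Q_L.$$
Since $y-y'=\pi_SJ(s_y-s_{y'})$, Proposition \ref{P:jets}(iii) shows that each coordinate of $y-y'$ has modulus at most $2\ell^n\gamma/c=t/2$. So $\Phi$ is a $t$-embedding of $Y$, and \eqref{e:lebesgue} gives
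$$\Widim_\varepsilon(\Yc,\dist_L)+2(L/\ell)^{2n}\geq\dim Y\geq(2\rho(\Xc)-C\eta)L^{2n}.$$
Divide by $L^{2n}$ and let $L\to\infty$. As $\ell\geq1/\eta$, we get $\mdim\Yc\geq2\rho(\Xc)-C\eta$. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
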